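# The hp-FEM on polyhedra: no pollution and exponential convergence for the Maxwell and Helmholtz equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the time-harmonic Maxwell and Helmholtz equations inside or outside an arbitrary Lipschitz polyhedron in ℝ³. The coefficients are piecewise analytic and may jump across polyhedral interfaces. We prove that standard conforming hp elements on geometric meshes are quasi-optimal, uniformly in the wavenumber $k$, with $O(k^3)$ unknowns, whenever the solution operator is polynomially bounded. For real positive definite coefficients we prove this bound for all $k$ outside a set of finite measure. We also obtain exponential convergence of hp edge elements on polyhedra. The proof adapts the frequency splitting of Melenk and Sauter, with a filter built from bi-Lipschitz flows that preserve all faces, edges and corners.

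## 1. Introduction

A discretization of a three-dimensional wave problem is *pollution-free* if it is quasi-optimal, uniformly in $k$, with $O(k^3)$ unknowns.

### Previous results

**Helmholtz.** Melenk and Sauter proved that the hp-FEM is pollution-free for analytic boundaries and convex plane polygons [22, 23]. Esterhazy and Melenk treated general plane polygons [16]. Variable coefficients with analytic obstacles and interfaces are treated in [4, 17]. Galkowski, Meliani and Spence [18] recently allowed Gevrey boundaries and interfaces.

**Maxwell.** Melenk and Sauter treated the ball with transparent boundary conditions [24] and analytic domains with impedance conditions [25]. Melenk and Wörgötter [26] allow piecewise analytic coefficients. They require the boundary and the interfaces to be mutually disjoint closed analytic surfaces. Fixed-order results for sufficiently smooth geometries are in [10].

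These hp results assume or prove a polynomial bound on the solution operator. None allows an obstacle or interface with edges or corners in three dimensions.

**Polyhedra at fixed $k$.** For elliptic problems, weighted analytic regularity [12] and convergence at the rate $\exp(-cN^{1/5})$ in the number $N$ of unknowns [29] are known. For Maxwell's equations, exponential convergence is known in plane polygons, with nodal elements and weighted regularization [13]. For edge elements on polyhedra, the known results give algebraic rates and discrete compactness on anisotropic meshes at fixed degree [6, 21], and discrete compactness for the p-version on a fixed mesh [5].

### What is new

To my knowledge, the following results are new.

1. The hp-FEM is pollution-free on three-dimensional polyhedra, for both equations (Theorem 1, Corollary 4). Re-entrant edges, junctions of several materials and arbitrary topology are allowed.
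2. The hp edge element method converges exponentially on polyhedra (Theorem 2). This is new even for fixed $k$ and constant coefficients.
3. Our spaces admit $L^2$-bounded commuting projections, uniformly in both degree and aspect ratio (Proposition 5). Compare [11] for fixed degree on shape-regular meshes and [7] for plane multipatch spaces.
4. The Maxwell scattering problem is polynomially stable for most frequencies (Theorem 3). For Helmholtz this is due to Lafontaine, Spence and Wunsch [20].

### Method

In [24], fields are split by truncating a spherical harmonic expansion at degree proportional to $k$. The high-frequency part satisfies $k$-uniform estimates. The low-frequency part leads to dual problems with analytic solutions, whose exponential approximability absorbs any power of $k$.

A polyhedron has no continuous rotational symmetry, but it does carry commuting bi-Lipschitz flows under which the equations keep their form. We filter with respect to these flows. Cartan's formula shows that the high-frequency part is small modulo gradients. The dual solutions are analytic in the flow parameters, which is the anisotropic regularity that geometric meshes need. No edge or corner expansions are used.

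Deriving analyticity from a family of diffeomorphisms is the "parameter trick" associated with Angenent [1]. The projection uses the smoothing-and-correction idea of Schöberl [28] and Christiansen–Winther [11]. Tensor-product geometric meshes have been used for the fractional Laplacian on cuboids [2].

## 2. Setting and results

### 2.1 The problems

We identify fields with differential forms, so $d$ is grad, curl and div on 0-, 1- and 2-forms. Fix $\ell=0$ (Helmholtz) or $\ell=1$ (Maxwell). Dot products are bilinear, and $\|\cdot\|$ is the $L^2$ norm. We treat two settings together.

**(C) Bounded domain.** $\Omega$ is a bounded Lipschitz domain, $D=\Omega$ and $\Gamma=\partial\Omega$.

**(S) Scattering.** The obstacle $O$ is a bounded Lipschitz open set, possibly empty. The set $B$ is bounded, open and convex, and contains $0$ and $\overline O$. The computational domain $\Omega=B\setminus\overline O$ is connected, and $\Gamma=\partial O$. We put $D=B_R\setminus\overline O$, where $B_R$ is a ball containing $\overline{4B}$.

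Let $X$ be the closure of the smooth $\ell$-forms on $\overline D$ that vanish near $\Gamma$, in the norm
$$\|v\|_X^2=\|v\|^2+k^{-2}\|dv\|^2,\qquad k\ge1 .$$
Thus $\Gamma$ is sound-soft or perfectly conducting. Define $X(\Omega)$ in the same way on $\Omega$, and let $X_0\subset X$ be the closure of $C_c^\infty(D)$. Set
$$a(u,v)=\int_D\big(k^{-2}\alpha\,du\cdot dv-\beta u\cdot v\big)+b(u,v).$$
In (C), $b=0$. In (S), $\alpha=\beta=1$ outside $B$, and $b$ is the exact outgoing Dirichlet-to-Neumann (capacity) form on $\partial B_R$ [24, 27]. It depends only on the traces on $\partial B_R$, so it vanishes if one argument lies in $X_0$. We need no $k$-uniform bound on $b$.

The coefficients are bounded complex matrix fields, independent of $k$; for $\ell=0$, $\beta$ is scalar. Each $\gamma\in\{\alpha,\beta\}$ is *coercive*: $\operatorname{Re}(\theta_\gamma\,\gamma(x)\xi\cdot\bar\xi)\ge|\xi|^2$ for some constant $\theta_\gamma\in\mathbb C$.

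Let $\rho=\rho(k)$ be the norm of the inverse of the operator $X\to X'$ defined by $a$. Put $\rho=\infty$ if it is not invertible.

### 2.2 The finite element spaces

A *cubical structure* on $\Omega$ consists of a union $\mathcal C$ of three-dimensional faces of some cube $[0,1]^m$ and a homeomorphism $\Psi:\mathcal C\to\overline\Omega$. On each closed 3-face, $\Psi$ must be real analytic with nonvanishing Jacobian. The images of the 3-faces are the *patches*, and $\partial\Omega$ is a union of patch faces. On each patch, three of the functions $x_1,\dots,x_m$ are coordinates and the others equal $0$ or $1$.

**Standing assumption.** $\Omega$ has a cubical structure, and $\alpha,\beta$ are analytic on each closed patch.

Every Lipschitz polyhedron has a cubical structure compatible with any given polyhedral partition. Take a compatible triangulation with vertices $v_1,\dots,v_m$ and hat functions $\lambda_i$, and set
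$$x_i=\frac{\lambda_i}{\max_j\lambda_j},\qquad \Psi(x)=\frac{\sum_i x_iv_i}{\sum_i x_i}.$$
This is the usual splitting of each tetrahedron into four hexahedra. In (S) one may therefore take $B$ to be a cube. Curved patches are also allowed: adding a radial shell, with one more coordinate, makes $B$ a ball.

Let $1/h\ge2$, $L\ge1$ and $p\ge1$ be integers. Take the uniform mesh of width $h$ on $[0,1]$ and add the nodes $2^{-j}h$ and $1-2^{-j}h$ for $1\le j\le L$. The two end intervals have length $\delta=2^{-L}h$. Let $\mathcal P^0$ be the continuous piecewise polynomials of degree $\le p$, and $\mathcal P^1$ the piecewise polynomials of degree $\le p-1$.

The space $V^j$ consists of the $j$-forms on $\Omega$ with two properties:

- On each patch, $v=\sum_Jv_J\,dx^J$, where $v_J$ lies in the tensor product with factor $\mathcal P^1$ in the directions $i\in J$ and $\mathcal P^0$ in the others.
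- The traces agree on common faces, edges and vertices of patches, and vanish on $\Gamma$.

Thus $V^0$ and $V^1$ are the standard hexahedral Lagrange and first-kind Nédélec spaces. We have $dV^j\subset V^{j+1}$ and
$$N:=\dim V^\ell\le C\,p^3(h^{-1}+2L)^3. \tag{1}$$

Put $X_h=\{v\in X:v|_\Omega\in V^\ell\}$. A *Galerkin approximation* of $u\in X$ is an element $u_h\in X_h$ with $a(u-u_h,v)=0$ for all $v\in X_h$. In (S), the Dirichlet problem outside $B$ is well posed [27], so the exterior unknown can be eliminated. What remains is the usual $N\times N$ system with the exact transparent condition on $\partial B$.

### 2.3 Results

Unless stated otherwise, $C$, $c>0$ and the constants implied by $\lesssim$ and $\asymp$ depend only on the geometry, the cubical structure and $\alpha,\beta$.

**Theorem 1 (quasi-optimality).** There is $C_0$ with the following property. If $k\ge1$, $\rho<\infty$ and
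$$p\ge C_0\big(kh+\log(2+\rho)\big),\qquad L\ge C_0\log\big(k(2+\rho)\big), \tag{2}$$
then every $u\in X$ has a unique Galerkin approximation, and
$$\|u-u_h\|_X\le C_0\inf_{w\in V^\ell}\|u-w\|_{X(\Omega)} .$$

**Theorem 2 (exponential convergence).** Assume (2), and let $a(u,v)=\int_\Omega f\cdot v+F_\infty(v)$ for all $v\in X$, with the following data.

- On each patch, $f\circ\Psi$ extends holomorphically to a complex $r_f$-neighbourhood of the cube, with modulus at most $e^{A_fk|\operatorname{Im}x|}$.
- In (C), $F_\infty=0$. In (S), $\|F_\infty\|_{X'}\le1$ and $F_\infty$ vanishes on forms supported in $3B$.

Then, with constants depending also on $r_f$ and $A_f$,
$$\|u-u_h\|_X\le C(1+\rho)\big(e^{Ckh-cp}+ke^{-cL}\big).$$
In particular, for fixed $k$ and $h$ and $L=p\to\infty$, the error is $O(\exp(-c'N^{1/6}))$ for some $c'>0$.

The term $F_\infty$ covers incident waves. If $\chi\in C_c^\infty(4B)$ equals one on $3B$, then $u^{\rm tot}-(1-\chi)u^{\rm inc}$ is outgoing, equals the total field in $\Omega$, and has a source of this type up to normalization.

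**Theorem 3 (most frequencies).** Let $\alpha,\beta$ be real, symmetric and positive definite. There is a set $\mathcal E$, with $|\mathcal E\cap[k_0,\infty)|\le C/k_0$ for all $k_0\ge1$, such that $\rho(k)\le Ck^{10}$ for $k\in[1,\infty)\setminus\mathcal E$.

**Corollary 4 (no pollution).** For each $M$ there is $C_1$ with the following property. Let $k\ge2$ and $\rho(k)\le k^M$, and choose
$$C_1\log k\le p=L\le\sqrt k,\qquad 1/h=\lceil C_1k/p\rceil .$$
Then $N=O(k^3)$ and the method is quasi-optimal with constant $C_0$. For real positive definite coefficients, this applies to every Lipschitz polyhedral cavity or scatterer, for all large $k\notin\mathcal E$.

The corollary follows by substitution in (1) and (2). For Helmholtz scattering by a star-shaped polyhedron with $\alpha=\beta=1$, one has $\rho\lesssim k$ [9], so no frequencies are excluded.

**Scope.** The results concern the hexahedral meshes above. We do not treat impedance conditions, and we do not claim the exponent $1/5$ known for scalar problems on more economical meshes.

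### 2.4 Standard tools

On a bounded Lipschitz domain we use two known facts.

**(F1) Regular decomposition** [14]. Each $v\in H(\operatorname{curl})$ can be written as $v=w+\nabla\varphi$, with $\varphi\in H^1$, where $w$ depends linearly on $v$ and $\|w\|_{H^1}\lesssim\|v\|+\|\operatorname{curl}v\|$. If $v\in H_0(\operatorname{curl})$, one can take $\varphi\in H_0^1$.

**(F2) Higher integrability** [19]. The $L^2$-orthogonal projections onto $\nabla H^1_0$ and onto $\nabla H^1$ are bounded on $L^{q_0}$ for some $q_0>2$.

We also use an extension operator $E:X(\Omega)\to X_0$, bounded uniformly in $k$. In (C) it is the identity. In (S), pull back by the bi-Lipschitz reflection $\sigma y\mapsto(2-\sigma)y$, for $y\in\partial B$ and $\sigma$ near $1$, and multiply by a fixed cutoff.

Below, in case (C), all cutoffs equal one and all support conditions involving $B$ are void.

## 3. A commuting projection

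**Proposition 5.** There are projections $\Pi$ from the $L^2$ $j$-forms on $\Omega$ onto $V^j$, $0\le j\le 3$, with $\|\Pi u\|\lesssim\|u\|$ uniformly in $h,L,p$. They satisfy $d\Pi u=\Pi du$ whenever $du\in L^2$ and $u$ has zero trace on $\Gamma$.

**Proof.** Put $\eta=\delta/p^2$.

*Step 1: one dimension.* Place the $p+1$ Gauss–Lobatto nodes in every mesh interval. This gives points $0=y_0<\dots<y_n=1$ and intervals $I_i=(y_i,y_{i+1})$ of lengths $\Delta_i$.

In an element of length $H$ with reference coordinate $\xi\in[-1,1]$, the classical spacing estimate is $\Delta_i\asymp H(p^{-1}\sqrt{1-\xi^2}+p^{-2})$ on $I_i$ [3]. Adjacent elements have comparable lengths, so $\Delta_i\asymp\Delta_{i+1}$ and $\Delta_0=\Delta_{n-1}\asymp\eta$.

Polynomials of degree $p$ on $[-1,1]$ satisfy $\|\sqrt{1-\xi^2}\,v'\|\lesssim p\|v\|$ and Markov's inequality $\|v'\|\lesssim p^2\|v\|$. Hence
$$\sum_i\Delta_i^2\|v'\|_{L^2(I_i)}^2\lesssim\|v\|^2\qquad(v\in\mathcal P^0).\tag{3}$$
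By [8], $v\in\mathcal P^0$ and its piecewise linear interpolant at the $y_i$ have uniformly equivalent $L^2$ norms and $H^1$ seminorms:
$$\|v\|^2\asymp\sum_i\Delta_i\big(|v(y_i)|^2+|v(y_{i+1})|^2\big),\qquad \|v'\|^2\asymp\sum_i\frac{|v(y_{i+1})-v(y_i)|^2}{\Delta_i}.\tag{4}$$

Fix $0<\varepsilon<1$. Define $Tf\in\mathcal P^0$ to equal $f$ at $0$ and $1$, and to equal the mean of $f$ over $(y_i,y_i+\varepsilon\Delta_i)$ at each interior node $y_i$. Then
$$|Tf(y_i)-f(y_i)|^2\le\varepsilon\Delta_i\|f'\|^2_{L^2(I_i)}.$$
By (3) and (4), $\|(Tf)'\|\lesssim\|f'\|$ for $f\in H^1$, and
$$\|v-Tv\|\lesssim\varepsilon^{1/2}\|v\|,\qquad\|(v-Tv)'\|\lesssim\varepsilon^{1/2}\|v'\|\qquad(v\in\mathcal P^0).$$
For a small fixed $\varepsilon$, the Neumann series inverts $T|_{\mathcal P^0}$, with uniform bounds in both the norm and the seminorm.

The operator $\pi^0=(T|_{\mathcal P^0})^{-1}T$ is a projection onto $\mathcal P^0$ that preserves endpoint values. It satisfies $\|(\pi^0f)'\|\lesssim\|f'\|$. By (4) it also satisfies $\|\pi^0f\|\lesssim\|f\|_{L^2(\mu)}$, where $\mu$ is Lebesgue measure plus point masses $\eta$ at $0$ and $1$.

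Therefore $\pi^1g=(\pi^0\int_0^xg)'$ is a uniformly $L^2$-bounded projection onto $\mathcal P^1$, and $\pi^1f'=(\pi^0f)'$.

*Step 2: tensor products.* On each patch, define $\Pi_0u$ by applying to $u_J$ the operator $\pi^1$ in the directions $i\in J$ and $\pi^0$ in the others. This map is uniformly bounded from $L^2(\mu_J)$ to $L^2$. Here $\mu_J$ is the product measure with factor $dx$ for $i\in J$ and $\mu$ otherwise.

Let $u$ be smooth on $\overline\Omega$ and vanish near $\Gamma$. Since $\pi^0$ preserves endpoint values, the trace of $\Pi_0u$ on a patch face, edge or vertex is the corresponding lower-dimensional operator applied to the trace of $u$. Hence $\Pi_0u\in V^j$. Also $d\Pi_0u=\Pi_0du$.

Cut every reference cube into cubes of side $\eta$. Each of their images $Q$ lies in a single element. Put $[w]^2=\sum_Q\eta^3\|w\|_{L^\infty(Q)}^2$. Each closed small cube has $\mu_J$-measure $O(\eta^3)$, so for smooth $u$ as above,
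$$\|\Pi_0u\|\lesssim[u].\tag{5}$$
All elements have reference side lengths at least $\delta$. By Markov's inequality, each elementwise derivative of a discrete form costs at most $C/\eta$. Using also the scaled embedding $H^2\subset L^\infty$ on the small cubes, we get
$$[v]+\eta[dv]+\eta\|dv\|\lesssim\|v\|\qquad(v\in V^j).\tag{6}$$

*Step 3: smoothing.* Since $\Omega$ is Lipschitz, there are a smooth compactly supported field $\nu$ and constants $r_*,s_*>0$ with the following property [15]. For $|y|\le r_*$ and $0<s\le s_*$, the diffeomorphisms
$$\psi_{s,y}(x)=x+s(\nu(x)+y)$$
map $\Gamma$ into the complement of $\overline\Omega$. In (S), take $\nu(x)=-x$ near $\partial B$ and decrease $r_*,s_*$, so that they also map $\overline B$ into $B$.

Extend forms by zero across $\Gamma$. With a smooth probability density $\omega$ supported in $|y|<r_*$, set
$$M_su=\int\omega(y)\,\psi_{s,y}^*u\,dy .$$
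The form $M_su$ is smooth on $\overline\Omega$ and vanishes near $\Gamma$. The operator $M_s$ commutes with $d$ on forms with zero trace on $\Gamma$.

Take $s=\varepsilon\eta$ with a new small $\varepsilon$. The value $|M_su(x)|$ is at most $Cs^{-3/2}$ times the $L^2$ norm of $u$ within distance $Cs$ of $x$. Finite overlap and (5) give
$$\|\Pi_0M_su\|\lesssim\varepsilon^{-3/2}\|u\|.\tag{7}$$

For $v\in V^j$ and $0<s'<s$, Cartan's homotopy formula gives $M_sv-M_{s'}v=d\Theta v+\Theta dv$. Here $\Theta=0$ on 0-forms, and otherwise
$$(\Theta v)_x(\tau_1,\dots,\tau_{j-1})=\int_{s'}^s\!\!\int\omega(y)\,v_{\psi_{t,y}(x)}\big(\nu(x)+y,\,D\psi_{t,y}\tau_1,\dots,D\psi_{t,y}\tau_{j-1}\big)\,dy\,dt .$$
The form $\Theta v$ is smooth, vanishes near $\Gamma$, and satisfies $[\Theta v]\lesssim s[v]$. By (5) and (6),
$$\|\Pi_0(M_s-M_{s'})v\|\le\|d\Pi_0\Theta v\|+\|\Pi_0\Theta dv\|\lesssim\eta^{-1}s[v]+s[dv]\lesssim\varepsilon\|v\|.\tag{8}$$

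We claim that $\Pi_0M_{s'}v\to v$ as $s'\to0$. Fix a patch and $J$. The measure $\mu_J$ is carried by those open faces of the cube, of any dimension, to which all $\partial_i$ with $i\in J$ are tangent. At almost every point $x$ of such a face, $v$ has a limit from each adjacent patch. If $x\in\Gamma$, it also has the limit zero from outside. By the definition of $V^j$, all these limits take the same value on $(\partial_i)_{i\in J}$. Thus $(M_{s'}v)_J\to v_J$ boundedly and $\mu_J$-almost everywhere, which proves the claim.

Now (8) gives $\|\Pi_0M_sv-v\|\le\frac12\|v\|$ on every $V^j$, for a small fixed $\varepsilon$. By (7), the operator
$$\Pi=(\Pi_0M_s|_{V^j})^{-1}\Pi_0M_s$$
is a uniformly bounded projection. It commutes with $d$ because both factors do. ∎

## 4. Flows and the frequency filter

### 4.1 The flows

Define a smooth vector field on $[0,1]$, vanishing at the endpoints, by
$$\frac1{W(x)}=\frac1h+\frac1x+\frac1{1-x},$$
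and let $\phi_t$ be its flow. We have $\frac13\min(h,x,1-x)\le W(x)\le\min(h,x,1-x)$. Hence
$$W\asymp|I|\quad\text{on every mesh interval }I\text{ except the two end intervals}.\tag{9}$$
For $0<x<1$ and complex $z$ with $|z-x|\le W(x)/4$,
$$\Big|\frac1{W(z)}-\frac1{W(x)}\Big|\le\frac13\Big(\frac1x+\frac1{1-x}\Big)\le\frac1{3W(x)} .\tag{10}$$
By Cauchy's existence theorem, $t\mapsto\phi_t(x)$ is therefore holomorphic for $|t|<1/6$. Since $\partial_x\phi_t=W(\phi_t(x))/W(x)$, it satisfies
$$|\phi_t(x)-x|\le\tfrac32h|t|,\qquad |\partial_t\phi_t|\le\tfrac32h,\qquad \tfrac34\le|\partial_x\phi_t|\le\tfrac32 .\tag{11}$$

For $1\le i\le m$ and real $t$, let $\Phi^i_t:\overline\Omega\to\overline\Omega$ replace $x_i$ by $\phi_t(x_i)$ and fix the other coordinates. This is well defined, because $\phi_t$ fixes $0$ and $1$ and so every face of $[0,1]^m$ is preserved. In (S), extend it to $\overline D$ by
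$$\Phi^i_t(\sigma y)=\sigma\,\Phi^i_{t\max(2-\sigma,0)}(y),\qquad y\in\partial B,\ \sigma\ge1 .$$
It is the identity outside $2B$. The collar $\overline{2B}\setminus B$ is covered by further analytic patches $(x,\sigma)\mapsto\sigma\Psi(x)$, with $x$ in a boundary 2-face. Their Jacobians do not vanish, since $B$ is convex and contains $0$.

The $\Phi^i_t$ are commuting one-parameter groups of homeomorphisms, smooth on each closed patch. They are therefore bi-Lipschitz. Their generators $Y_i$ are Lipschitz fields with $|Y_i|\lesssim h$.

The pullbacks $U_i(t)=(\Phi^i_t)^*$ form commuting, strongly continuous groups on $L^2$ and on $X$, and they commute with $d$. By (11) and the group law, their norms are at most $Ce^{C|t|}$.

Fix $i$ and put $a_t(v,w)=a(U_i(-t)v,U_i(-t)w)$. Change variables by $\Phi^i_t$ on each patch. The new coefficients are the old ones in patch coordinates, evaluated at $\Phi^i_t(x)$ and multiplied by entries of $D\Phi^i_t$, of its inverse, and by $(\det D\Phi^i_t)^{\pm1}$. By (11) and patchwise analyticity, they extend holomorphically and boundedly to a disc in $t$ that is independent of $h$. The form $b$ is unchanged. So for a fixed $r\in(0,1/8]$ and small real $t$,
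$$a_t=a+\sum_{n\ge1}t^na_n,\qquad|a_n(v,w)|\lesssim r^{-n}\|v\|_X\|w\|_X .\tag{12}$$

### 4.2 Smallness modulo gradients

Let $K=\{0\}$ if $\ell=0$, and $K=\nabla H_0^1(D)$ if $\ell=1$. Put
$$|v|_*=\inf_{w\in K}\|v-w\| .$$
For smooth $v$ vanishing near $\Gamma$, Cartan's formula on each patch reads
$$U_i(t)v-v=d\int_0^tU_i(s)\,\iota_{Y_i}v\,ds+\int_0^tU_i(s)\,\iota_{Y_i}dv\,ds ,$$
where $\iota$ denotes contraction. For $\ell=0$ the first term is absent. For $\ell=1$ it is the gradient of a Lipschitz function vanishing on $\partial D$, so it lies in $K$. By density,
$$|U_i(t)v-v|_*\lesssim h|t|e^{C|t|}\|dv\|\qquad(v\in X).\tag{13}$$

### 4.3 The filter

For $\lambda\ge1$ let
$$\omega_\lambda(t)=c_\lambda\Big(\frac{\sin\lambda t}{\lambda t}\Big)^4e^{-t^2},\qquad\int_{\mathbb R}\omega_\lambda=1,$$
so that $c_\lambda\asymp\lambda$. The low-frequency operator is
$$S=S_1\cdots S_m,\qquad S_i=\int_{\mathbb R}\omega_\lambda(t)U_i(t)\,dt .$$

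**Lemma 6.** The following hold uniformly in $\lambda$.

1. $S$ is bounded on $L^2$, and $SK\subset K$.
2. $|v-Sv|_*\lesssim(kh/\lambda)\|v\|_X$ for $v\in X$.
3. For each $i$, the map $t\mapsto SU_i(-t)$ extends holomorphically to $|t|\le1$, with $L^2$ operator norm $\lesssim e^{5\lambda}$.

**Proof.** We have $\int\omega_\lambda e^{C|t|}\lesssim1$ and $\int\omega_\lambda|t|e^{C|t|}\lesssim1/\lambda$. The space $K$ is closed and invariant under the flows, which gives (1).

For (2), write $I-S=\sum_i(I-S_i)S_{i+1}\cdots S_m$. Then apply (13), using that each $S_j$ is bounded and commutes with $d$.

For (3), use $S_iU_i(-t)=\int\omega_\lambda(s+t)U_i(s)\,ds$. Since $|\sin z/z|\le e^{|\operatorname{Im}z|}$, we have $|\omega_\lambda(s+t)|\lesssim\lambda e^{4\lambda}e^{-s^2+2|s|}$ for $|t|\le1$. ∎

## 5. Problems with low-frequency data

**Lemma 7 (Gårding inequality).** Let $Z=X_0$ or $Z=X_0\cap X_h$. For $v\in Z$,
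$$\|v\|_X\lesssim\sup_{0\ne w\in Z}\frac{|a(v,w)|}{\|w\|_X}+|v|_* .$$
The same holds with the arguments of $a$ exchanged.

**Proof.** Call the supremum $A$. Write $v=g+v_0$, where $g$ is the $L^2$ projection of $v$ onto $K\cap Z$. Testing with $\bar g$ and using coercivity of $\beta$ gives $\|g\|\lesssim A+\|v_0\|$. Testing with $\bar v$ and using coercivity of $\alpha$ gives $k^{-2}\|dv\|^2\lesssim A\|v\|_X+\|v\|^2$. Hence $\|v\|_X\lesssim A+\|v_0\|$.

It remains to show $\|v_0\|\lesssim|v|_*$ when $\ell=1$ and $Z=X_0\cap X_h$. Given $\varphi\in H_0^1(D)$, put $\psi=\varphi-\Pi\varphi$ on $\Omega$. Since $\Pi v=v$ there, we have $\nabla\psi=(I-\Pi)(\nabla\varphi-v)$. If $\Gamma$ is empty, subtract from $\psi$ its mean; constants then belong to $V^0$. Poincaré's inequality gives $\|\psi\|_{H^1(\Omega)}\lesssim\|v-\nabla\varphi\|$. The field $\nabla(\varphi-E\psi)$ lies in $K\cap Z$, and its distance from $v$ is $\lesssim\|v-\nabla\varphi\|$. ∎

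Let $\kappa\ge0$. Call $G\in X'$ **$\kappa$-regular** if $\|G\|_{X'}\le1$ and the following two conditions hold.

- **(R1)** For each $i$ and small real $t$, $G\circ U_i(-t)=\sum_nt^nG_n$ with $\|G_n\|_{X'}\le e^\kappa r^{-n}$.
- **(R2)** For $v\in X$ supported in $3B$, $G(v)=\int_D(f+g)\cdot v$. Here $\|f\|_{L^\infty}+\|g\|\le1$, and $\int_D g\cdot w=0$ for all $w\in K$.

**Proposition 8.** Let $\rho<\infty$, $p\ge3$, and let $G$ be $\kappa$-regular. If $a(\cdot,z)=G$ or $a(z,\cdot)=G$, then
$$\|z-\Pi z\|_{X(\Omega)}\lesssim\epsilon(\kappa):=(\rho+e^\kappa)e^{kh-cp}+k(1+\rho)e^{-cL}.$$

**Proof.** We treat $a(\cdot,z)=G$. The other case is the same with the coefficients transposed.

*Step 1: analyticity along the flows.* Fix $i$ and put $z(t)=U_i(t)z$. Then $a_t(v,z(t))=G(U_i(-t)v)$ for all $v\in X$. Since $a$ is invertible, (12) and (R1) show that $z(t)=\sum_nt^nz_n$ in $X$ for sufficiently small $t$. We need a uniform radius and bound.

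For $n\ge1$ we have $z_n\in X_0$, because $z(t)-z\in X_0$. Comparing coefficients gives
$$a(v,z_n)=G_n(v)-\sum_{j=1}^na_j(v,z_{n-j}).$$
By the group law, $(U_i(s)z_{n-1}-z_{n-1})/s\to nz_n$ as $s\to0$. So (13) gives $n|z_n|_*\lesssim kh\|z_{n-1}\|_X$.

Put $\xi_n=\|z_n\|_X$, so that $\xi_0\le\rho$. Lemma 7 yields
$$\xi_n\le C_2\Big(e^\kappa r^{-n}+\sum_{j=1}^nr^{-j}\xi_{n-j}+\frac{kh}n\,\xi_{n-1}\Big),\qquad n\ge1 .$$
Let $r_1=r/(2C_2+1)$, and let $\Xi(t)$ be any partial sum of $\sum_n\xi_nt^n$. For $0\le t\le r_1$,
$$\Xi(t)\le\rho+\tfrac12e^\kappa+\tfrac12\Xi(t)+C_2kh\int_0^t\Xi(s)\,ds .$$
Gronwall's inequality gives
$$\sum_n\xi_nr_1^n\le A:=(2\rho+e^\kappa)e^{kh}.\tag{14}$$

*Step 2: higher integrability.* We show that, for a fixed $q\in(2,6]$,
$$\|z\|_{L^q(\Omega)}+k^{-1}\|dz\|_{L^q(\Omega)}\lesssim k(1+\rho).\tag{15}$$

We use Meyers' perturbation argument. Let $\gamma$ be bounded and coercive, and let $\mathcal H$ be $H_0^1(D)$ or $H^1(D)$. For $q>2$ close to $2$,
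$$v-w\in\nabla\mathcal H,\quad\gamma v-w'\perp\nabla\mathcal H\quad\Longrightarrow\quad\|v\|_{L^q}\lesssim\|w\|_{L^q}+\|w'\|_{L^q}.\tag{16}$$
To see this, multiply $\gamma$ and $w'$ by a constant so that $\|I-\gamma\|_{L^\infty}<1$. Let $P$ be the orthogonal projection onto $\nabla\mathcal H$. Then
$$v-w=P(I-\gamma)(v-w)+P(w'-\gamma w).$$
By (F2) and Riesz–Thorin interpolation, $P(I-\gamma)$ is a contraction on both $L^2$ and $L^q$. This proves (16).

We also use that every $s\in L^2(D)$ is the divergence of a field with $L^6$ norm $\lesssim\|s\|$, obtained from the Newton potential.

Choose $\chi_1,\chi_2\in C_c^\infty(3B)$ with $\chi_2=1$ near $\overline B$ and $\chi_1=1$ near $\operatorname{supp}\chi_2$. Note that $\alpha=\beta=1$ on the supports of their gradients.

Let $\ell=0$. By (R2), $\|\operatorname{div}(\alpha^T\nabla(\chi_1z))\|\lesssim k^2(1+\rho)$. Apply (16) with $v=\nabla(\chi_1z)$, $w=0$ and $\mathcal H=H^1_0$. Together with $H^1\subset L^6$, this gives (15).

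Let $\ell=1$. Testing with gradients and using (R2) gives $\operatorname{div}(\beta^Tz+f)=0$ in $D\cap3B$. Hence $\|\operatorname{div}(\beta^T\chi_1z+\chi_1f)\|\lesssim1+\rho$. Apply (F1) to $\chi_1z\in H_0(\operatorname{curl})$, and then (16) with $\gamma=\beta^T$ and $\mathcal H=H_0^1$. This gives $\|\chi_1z\|_{L^q}\lesssim k(1+\rho)$.

Next let $v=\chi_2\alpha^T\operatorname{curl}z$. In $D\cap3B$ we have $\operatorname{curl}(\alpha^T\operatorname{curl}z)=k^2(\beta^Tz+f+g)$, so $\|v\|+\|\operatorname{curl}v\|\lesssim k^2(1+\rho)$. Moreover,
$$\alpha^{-T}v+\nabla\chi_2\times z=\operatorname{curl}(\chi_2z)\perp\nabla H^1(D).$$
The matrix $\alpha^{-T}$ is coercive. So (F1) and (16) with $\mathcal H=H^1$ give $\|v\|_{L^q}\lesssim k^2(1+\rho)$. This proves (15).

*Step 3: approximation.* By Proposition 5,
$$\|z-\Pi z\|_{X(\Omega)}\lesssim\operatorname{dist}_{L^2}(z,V^\ell)+\operatorname{dist}_{L^2}(k^{-1}dz,V^{\ell+1}).$$
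Let $\mathcal P_*\subset\mathcal P^0\cap\mathcal P^1$ consist of the continuous piecewise polynomials of degree $\le p-1$ that vanish at $0$ and $1$. A $j$-form whose components lie in $\mathcal P_*^{\otimes3}$ on every patch belongs to $V^j$.

It therefore suffices to approximate one component $w$ of $z$ or of $k^{-1}dz$ on one patch. The error of the $L^2$ projection onto $\mathcal P_*^{\otimes3}$ is at most the sum of the three one-directional errors. So we regard $w$ as a function of one coordinate $x=x_i$, with values in $L^2((0,1)^2)$.

On this component, $U_i(t)$ acts by composition with $\phi_t$, possibly followed by multiplication by $\partial_x\phi_t$. By (11) and (14), $t\mapsto w\circ\phi_t$ extends holomorphically to $|t|<r_1$, with $L^2$ norm $\lesssim A$. Its Taylor coefficients are $w_n=(W\partial_x)^nw/n!$, and $\|w_n\|\lesssim Ar_1^{-n}$.

For a mesh interval $I$ other than the two end intervals, put
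$$A_I^2=\sum_n(r_1/2)^{2n}\|w_n\|^2_{L^2(I)},\qquad\text{so that}\qquad\sum_IA_I^2\lesssim A^2 .$$
Since $Ww_n'=(n+1)w_{n+1}$, the one-dimensional Sobolev inequality and (9) give
$$\sup_I|w_n|\lesssim|I|^{-1/2}A_I(4/r_1)^n .$$
Taylor's theorem in the flow time shows that, for nearby $x,y\in I$,
$$w(y)=\sum_nw_n(x)\Big(\int_x^y\frac{ds}{W(s)}\Big)^n .$$
By (9) and (10), these series extend $w|_I$ holomorphically to the complex $c|I|$-neighbourhood of $I$, with bound $C|I|^{-1/2}A_I$.

Truncating the Chebyshev series gives a polynomial of degree $\le p-2$ with uniform error $\lesssim e^{-cp}|I|^{-1/2}A_I$ on $I$. Add an affine function so that it interpolates $w$ at both ends of $I$; the error bound persists. Together, these polynomials form a continuous function $\tilde w$ on $[\delta,1-\delta]$ with $L^2$ error $\lesssim Ae^{-cp}$.

On $[0,\delta]$ put $\tilde w(x)=(x/\delta)\,\tilde w(2\delta-x)$, and proceed symmetrically at $1$. Then $\tilde w$ lies in $\mathcal P_*$ as a function of $x$, and
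$$\|w-\tilde w\|\lesssim Ae^{-cp}+\|w\|_{L^2(\{x<2\delta\}\cup\{x>1-2\delta\})} .$$
By Hölder's inequality on the cube and (15), the last term is $\lesssim\delta^{1/2-1/q}k(1+\rho)$. Since $\delta\le2^{-L}$, the proposition follows. ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Suppose first that $u_h$ is a Galerkin approximation, and put $e=u-u_h$.

Let $G$ be $\kappa$-regular and let $a(\cdot,z)=G$. The form $z'=E(z|_\Omega-\Pi z)$ lies in $X_0$, and $z-z'\in X_h$. Galerkin orthogonality and Proposition 8 give
$$|G(e)|=|a(e,z')|\lesssim\epsilon(\kappa)\|e\|_X .\tag{17}$$

Fix a real $\zeta\in C_c^\infty(4B)$ with $\zeta=1$ on $3B$. Multiplication by $\zeta$ commutes with every $U_i(t)$. Given $w\in V^\ell$, put
$$y=E(u|_\Omega-w),\qquad v=\zeta e-y .$$
On $\Omega$ we have $v=w-u_h$, so $v\in X_0\cap X_h$. For $v'\in X_0\cap X_h$, orthogonality gives $a(v,v')=-a(y+(1-\zeta)e,v')$.

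Apply Lemma 7 to $v$ and part (2) of Lemma 6 to $\zeta e$. This gives
$$\|e\|_X\lesssim\|y\|_X+\frac{kh}\lambda\|e\|_X+\|(1-\zeta)e\|_X+|S(\zeta e)|_* .\tag{18}$$
We estimate the last two terms using (17).

First, $\|(1-\zeta)e\|_X=G(e)$, where $G=G_0((1-\zeta)\,\cdot)$ for some $G_0$ with $\|G_0\|_{X'}\le1$. This $G$ is invariant under the flows and vanishes on forms supported in $3B$. A fixed multiple of it is therefore $0$-regular.

Second, $|S(\zeta e)|_*=G(e)$, where $G=\int_DS(\zeta\,\cdot)\cdot g$ for some $g$ that annihilates $K$ and has $\|g\|\le1$. A fixed multiple of this $G$ is $5\lambda$-regular. Indeed, part (3) of Lemma 6 gives (R1). Part (1) gives (R2) with density $S^Tg$, where $S^T$ is the transpose of $S$ in $L^2$.

Thus (18) becomes
$$\|e\|_X\le C_3\|u-w\|_{X(\Omega)}+C_3\Big(\frac{kh}\lambda+\epsilon(5\lambda)\Big)\|e\|_X ,$$
with $C_3$ independent of $\lambda$. Choose $\lambda=1+4C_3kh$. Then
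$$\epsilon(5\lambda)\lesssim(1+\rho)\big(e^{Ckh-cp}+ke^{-cL}\big).$$
For $C_0$ large, (2) implies $p\ge3$ and $C_3\epsilon(5\lambda)\le1/4$. Hence $\|e\|_X\le2C_3\|u-w\|_{X(\Omega)}$.

Taking $u=0$ proves uniqueness. The Galerkin problem reduces to a finite square system, so existence follows. ∎

**Proof of Theorem 2.** Let $F=a(u,\cdot)$. The part $F_\infty$ is invariant under the flows. In $\int_\Omega f\cdot U_i(-t)v$, change variables as in the derivation of (12). By (11), the result is holomorphic in a fixed disc and bounded there by $Ce^{Ckh}\|v\|$.

After decreasing $r$ in terms of $r_f$, a fixed multiple of $F$ is therefore $Ckh$-regular, with $g=0$ in (R2). Apply Proposition 8 to $u$, and then Theorem 1 with $w=\Pi u$. For fixed $h$ and $L=p$, (1) gives $N=O(p^6)$. ∎

## 7. Proof of Theorem 3

We use a weak-type argument familiar from trace-class scattering theory.

Let $D_\infty=\Omega$ in (C) and $D_\infty=\mathbb R^3\setminus\overline O$ in (S). Let $\mathcal L\ge0$ be the self-adjoint operator in $L^2(D_\infty;\beta)$ associated with the form $\int\alpha\,du\cdot\overline{dv}$, with zero trace on $\Gamma$. All cutoffs below are real, smooth, compactly supported and equal to one near $\overline D$.

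If $\chi'=1$ near $\operatorname{supp}\chi$, testing with $\chi^2u$ gives
$$\|\chi\,du\|\lesssim\|\chi'u\|+\|\chi'\mathcal Lu\|\qquad(u\in\operatorname{Dom}\mathcal L).\tag{19}$$

*Step 1: a trace bound.* Let $D'$ be the intersection of $D_\infty$ with a large ball. With their natural norms, put
$$\mathcal Y=H_0^1(D')\quad(\ell=0),\qquad\mathcal Y=\{v\in H_0(\operatorname{curl},D'):\operatorname{div}\beta v\in L^2\}\quad(\ell=1).$$
The embedding $\mathcal Y\to L^2$ lies in the Schatten class $\mathfrak S_4$. Indeed, the embeddings $H^1\to L^2$ and $L^2\to H^{-1}$ have singular values $O(j^{-1/3})$. For $\ell=1$, write $v=w+\nabla\varphi$ by (F1) and test $\operatorname{div}\beta v$ with $\bar\varphi$. This gives $\|v\|\lesssim\|w\|+\|\operatorname{div}\beta v\|_{H^{-1}}$, which reduces the claim to those two embeddings.

For $\Lambda\ge8$ let $P=1_{[1,\Lambda]}(\mathcal L)$. If $\ell=1$, elements $u$ of its range are orthogonal to $\ker\mathcal L$, so $\operatorname{div}\beta u=0$. In both cases, (19) gives
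$$\|\chi Pf\|_{\mathcal Y}\lesssim\|\chi'Pf\|+\|\chi'P(\mathcal LP)f\|,\qquad\text{where }\|\mathcal LP\|\le\Lambda .$$
It follows first that $\|\chi P\|_{\mathfrak S_4}\lesssim\Lambda$ for every fixed cutoff. Hölder's inequality for Schatten norms then gives
$$\|\chi P\|_{\mathfrak S_2}\lesssim\Lambda\|\chi'P\|_{\mathfrak S_4}\lesssim\Lambda^2 .$$
Thus $\operatorname{tr}(\chi P\chi)\lesssim\Lambda^4$.

*Step 2: the cut-off resolvent.* The measure $\mathfrak m(I)=\chi\,1_{I\cap[1,\Lambda]}(\mathcal L)\,\chi$ takes values in the positive operators. Its total variation in the Hilbert space $\mathfrak S_2$ is therefore at most $\operatorname{tr}(\chi P\chi)\lesssim\Lambda^4$.

The Hilbert transform is of weak type $(1,1)$ on Hilbert-space-valued functions [30, Ch. II, §5]. Apply this to the Poisson integral of $\mathfrak m$. Uniformly in $y>0$, we obtain
$$\Big|\Big\{\tau\in\mathbb R:\Big\|\int\frac{d\mathfrak m(s)}{s-\tau-iy}\Big\|_{\mathfrak S_2}>\Lambda^4\Big\}\Big|\le C .$$
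For $\tau=k^2\in[\Lambda/4,\Lambda/2]$, the spectrum outside $[1,\Lambda]$ contributes $O(1)$ to the resolvent.

Put $R_y=k^2(\mathcal L-k^2-iy)^{-1}$. By Fatou's lemma, for $k^2$ in this interval and outside a set of measure $C$,
$$\|\chi R_y\chi\|\lesssim k^2\Lambda^4\lesssim k^{10}\quad\text{along some sequence }y\downarrow0.\tag{20}$$
In the variable $k$, the excluded set has measure $\lesssim\Lambda^{-1/2}$. Let $\mathcal E$ be the union of these sets over $\Lambda=8,16,\dots$, together with $[1,\sqrt2]$. It has the stated measure bound.

*Step 3: data in $X'$.* Let $k\notin\mathcal E$ and $F\in X'$. By restriction, $F$ acts on the form domain of $\mathcal L$. Solve the coercive problem $(k^{-2}\mathcal L+1)w=F$ on $D_\infty$. The $k$-weighted energy norm of $w$ is $\lesssim\|F\|_{X'}$.

Choose a cutoff $\chi_0$ with $\chi=1$ near $\operatorname{supp}\chi_0$, and put
$$f_y=(2+iy/k^2)\chi_0w-k^{-2}[\mathcal L,\chi_0]w,\qquad u_y=\chi_0w+R_yf_y .$$
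Then $k^{-2}(\mathcal L-k^2-iy)u_y=F$.

The commutator is a first-order operator supported outside $\overline D$. There $\alpha=\beta=1$, and $\operatorname{div}w=0$ if $\ell=1$. The interior div–curl estimate therefore gives $\|f_y\|\lesssim\|F\|_{X'}$ for $y\le1$. By (19) and (20), $\|u_y\|_X\lesssim k^{10}\|F\|_{X'}$ along the sequence.

On $D$, $u_y$ solves the truncated problem with wavenumber $\sqrt{k^2+iy}$. The Dirichlet-to-Neumann form on the sphere is continuous as $y\downarrow0$. A weak limit $u$ therefore satisfies $a(u,\cdot)=F$ and $\|u\|_X\lesssim k^{10}\|F\|_{X'}$.

Finally, $a$ is symmetric, so surjectivity implies injectivity. Hence $\rho(k)\lesssim k^{10}$. ∎
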